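\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\STop}{\mathrm{STop}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rmk}[theorem]{Remark}

\title{\Large\bf On Anosov diffeomorphisms and flows that cannot be deformed to their algebraic models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for $n\geq 13$ the standard $n$-torus has infinitely many Anosov diffeomorphisms which are isotopic to a single hyperbolic automorphism, but no two of which can be joined through Anosov diffeomorphisms, even up to smooth conjugacy, powers and finite covers. In particular, an Anosov diffeomorphism need not be deformable to a smooth conjugate of its linear model. We also obtain infinitely many deformation classes of Anosov flows topologically conjugate to the geodesic flow of any closed oriented hyperbolic manifold of even dimension at least $8$.
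\end{abstract}

\section{Introduction}

Let $\T^n=\R^n/\Z^n$ be the torus with its standard smooth structure, and let $\mathcal{A}(\T^n)$ be the space of its $C^1$ Anosov diffeomorphisms, with the $C^1$ topology. We call $f,g\in\mathcal{A}(\T^n)$ \textit{equivalent} if a path in $\mathcal{A}(\T^n)$ joins $f$ to $\phi g\phi^{-1}$ for some $C^1$ diffeomorphism $\phi$. Equivalence of smooth Anosov flows is defined in the same way, using paths of Anosov vector fields and smooth diffeomorphisms.

By Franks and Manning \cite{Fr,Man}, every $f\in\mathcal{A}(\T^n)$ is topologically conjugate to its linear part, the hyperbolic automorphism $L$ that it induces on $H_1(\T^n)$. The question is whether $f$ must also be equivalent to $L$. Farrell and Gogolev \cite{FG14} showed that this is so for $n=2$. They also showed that for $n\geq10$ the Anosov diffeomorphisms homotopic to $L$ fall into infinitely many components. However, each of the components they found contains a smooth conjugate of $L$, and they are told apart by the topological isotopy class of the conjugacy. Whether there are any other components is left open in \cite[Section 2]{FG14}. The exotic Anosov diffeomorphisms of \cite{FJ78,FG12} do not settle this. They are recognized by the smooth structure of the underlying manifold, which becomes standard in a finite cover.

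We show in this paper that there are infinitely many other components, already inside the isotopy class of $L$.

\begin{theorem}\label{th:torus}
Let $n=11$ or $n\geq13$. There are a hyperbolic automorphism $L$ of $\T^n$ and $C^\infty$ Anosov diffeomorphisms $f_0=L,f_1,f_2,\dots$ of $\T^n$ with the following properties.
\begin{enumerate}
\item[(a)] Each $f_j$ is smoothly isotopic to $L$, and is conjugate to $L$ by a homeomorphism isotopic to the identity.
\item[(b)] If $i\neq j$, then $f_i$ and $f_j$ are not equivalent. If $j\geq1$, then $f_j$ is not equivalent to an affine map.
\item[(c)] Statement (b) remains true when the $f_j$ are replaced by lifts of positive powers of them to a common finite cover of $\T^n$.
\end{enumerate}
If $n\equiv3\bmod4$, one can take for $L$ any hyperbolic automorphism whose stable and unstable subspaces have dimension at least $6$ and which preserves the orientations of both.
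\end{theorem}

The same phenomenon occurs for geodesic flows.

\begin{theorem}\label{th:flow}
Let $M$ be a closed oriented real hyperbolic manifold of even dimension $d\geq8$. Its unit tangent bundle carries infinitely many pairwise inequivalent $C^\infty$ Anosov flows, each topologically conjugate to the geodesic flow of $M$. None of them is equivalent to the geodesic flow of a negatively curved manifold.
\end{theorem}

Our starting point is an idea of Bustamante, Farrell and Jiang \cite{BFJ}. Let $\Diff(\D^u,\partial)$ be the group of diffeomorphisms of the $u$-disc which are the identity near the boundary. They observed that the Pontryagin classes discovered by Weiss \cite{W} give elements of infinite order in $\pi_*\Diff(\D^u,\partial)$ which survive the Gromoll maps
$$\pi_i\Diff(\D^u,\partial)\longrightarrow\pi_{i-1}\Diff(\D^{u+1},\partial).$$
They planted these elements in a disc inside a hyperbolic manifold without losing negative curvature, and detected the resulting bundles by Morlet's theorem and a splitting of the top cell. We plant the same elements in a hyperbolic dynamical system. The new point is that no parameter space is needed. The unstable foliation of one Anosov diffeomorphism is already a family of manifolds, parametrized by the stable directions. Hence a higher homotopy class of $\Diff(\D^u,\partial)$ can be an invariant of a single map.

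Let $\Top(u)$ be the group of homeomorphisms of $\R^u$ fixing the origin, and write $X_u=\Top(u)/O(u)$ for the homotopy fiber of $BO(u)\to B\Top(u)$. All stabilization maps $X_u\to X_{u+u'}$ are denoted by $\sigma$. Let
$$\mu:\pi_{s-1}\Diff(\D^u,\partial)\longrightarrow\pi_{s+u}X_u$$
be Morlet's homomorphism, whose definition is recalled in Section \ref{se:real}. It is an isomorphism for $u\geq5$ (\cite{BL}, \cite[Essay V]{KS}), and it takes the Gromoll map to $\sigma_*$ \cite[Theorem 1.3]{Bur}. Theorem \ref{th:torus} is deduced in Section \ref{se:pont} from the following criterion.

\begin{theorem}\label{th:crit}
Let $L_0$ be a hyperbolic automorphism of $\T^m$ whose stable and unstable subspaces have dimensions $s\geq2$ and $u\geq4$, and which preserves the orientations of both. Let $L_1$ be a hyperbolic automorphism of $\T^{m'}$, $m'\geq0$, with unstable dimension $u'$. Suppose that the composition
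$$\pi_{s-1}\Diff(\D^u,\partial)\otimes\Q\xrightarrow{\ \mu\ }\pi_mX_u\otimes\Q\xrightarrow{\ \sigma_*\ }\pi_mX_{u+u'}\otimes\Q$$
is nonzero. Then (a), (b) and (c) of Theorem \ref{th:torus} hold for $L=L_0\times L_1$ and a suitable sequence $f_j$.
\end{theorem}

\begin{rmk}
The idea of inserting a family of diffeomorphisms along the unstable leaves, in a region to which orbits rarely return, is due to Farrell and Jones \cite{FJ78} and was extended by Farrell and Gogolev \cite{FG12}. Our constructions are variants of theirs. Lemmas \ref{le:indep} and \ref{le:self} are leafwise versions of the Alexander trick at infinity, as used in \cite{FW} and \cite{BFJ2}.
\end{rmk}

\begin{rmk}
Theorem \ref{th:crit} also covers $n=6,9,12$; see Remark \ref{rm:low}. We do not treat the remaining dimensions, and we do not determine all components of $\mathcal{A}(\T^n)$.
\end{rmk}

Sections \ref{se:inv} and \ref{se:real} contain the proof of Theorem \ref{th:crit}. Theorem \ref{th:flow} is proved in Section \ref{se:flow}.

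\section{An invariant with values in $[\T^n,\Top(u)/O(u)]$}\label{se:inv}

In this section we attach a homotopy class $\xi(f)\in[\T^n,X_u]$ to an Anosov diffeomorphism $f$ with unstable dimension $u\geq4$, and explain how it distinguishes equivalence classes.

For $u\geq4$ the space $X_u$ is simply connected (\cite[Essay V]{KS}, \cite[\S8.7]{FQ}), so we need not distinguish free from based homotopy classes. By the Kister--Mazur theorem \cite{Kis}, a homotopy class of maps from a finite complex $Y$ to $X_u$ is the same as a concordance class of pairs $(E,\tau)$. Here $E$ is a vector bundle of rank $u$ over $Y$ and $\tau:E\to Y\times\R^u$ is an isomorphism of microbundles. Composing $\tau$ with a reflection of $\R^u$ defines an involution $r$ of $X_u$.

Let $\F$ be a foliation whose leaves are $C^1$ and tangent to a continuous bundle $E$. A \textit{plaque family} for $\F$ is a family of $C^1$ embeddings $e_p$ of a small ball in $E_p$ into the leaf through $p$, depending continuously on $p$ in the $C^1$ topology, such that $e_p(0)=p$ and $D_0e_p$ is the inclusion. Smooth foliations have plaque families. By the unstable manifold theorem \cite{HPS}, so do the unstable foliations of Anosov diffeomorphisms and the weak unstable foliations of Anosov flows. Along a path of Anosov systems the families can be chosen continuously. If $e'$ is a second plaque family, then
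$$v\longmapsto t^{-1}(e_p')^{-1}e_p(tv)$$
is an isotopy from $(e'_p)^{-1}e_p$ to the identity. So the choice of family will never matter.

Let $L$ be a hyperbolic automorphism of $\T^n$. Identify its unstable subspace linearly with $\R^u$, and let $\W_L$ be the foliation of $\T^n$ parallel to it. Suppose that $h$ is a homeomorphism of $\T^n$, homotopic to the identity, which maps the leaves of $\F$ onto those of $\W_L$. Computing in the universal cover, put
$$\tau_p(v)=h(e_p(v))-h(p)\in\R^u.$$
By invariance of domain, $\tau$ is an isomorphism of microbundles. We denote the class of $(E,\tau)$ by $\xi(\F,h)\in[\T^n,X_u]$. Changing the identification with $\R^u$ either preserves this class or composes it with $r$.

\begin{lemma}\label{le:indep}
The class $\xi(\F,h)$ does not depend on $h$.
\end{lemma}

\begin{proof}
Let $h'$ be another choice and let $\kappa:\R^n\to\R^n$ be a lift of $h'h^{-1}$. It commutes with $\Z^n$, so $\kappa-\mathrm{id}$ is bounded, and it permutes the affine subspaces parallel to $\R^u$. Therefore
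$$\kappa_z(v)=\kappa(z+v)-\kappa(z),\qquad v\in\R^u,$$
defines a continuous map $\T^n\to\Top(u)$, and $|\kappa_z(v)-v|$ is bounded uniformly in $z$ and $v$. Consequently $t\kappa_z(v/t)$, $0<t\leq1$, extends by the identity at $t=0$ to a null-homotopy of this map. Since $\tau'_p=\kappa_{h(p)}\circ\tau_p$, the two pairs are concordant.
\end{proof}

Now let $f$ be an Anosov diffeomorphism with linear part $L$ and let $\tilde f$ be a lift of it. The equation $\tilde h\tilde f=L\tilde h$ has a unique solution with $\tilde h-\mathrm{id}$ continuous and periodic. This solution is given by a geometric series, so it depends continuously on $\tilde f$, and $\|\tilde h-\mathrm{id}\|_{C^0}$ is bounded by a constant times $\|\tilde f-L\|_{C^0}$. The Franks--Manning theorem says that it covers a homeomorphism $h$ of $\T^n$. A conjugacy preserves unstable leaves, so we may define
$$\xi(f)=\xi(W^u_f,h).$$

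\begin{lemma}\label{le:prop}
The class $\xi(f)$ has the following properties, where equalities hold up to $r$.
\begin{enumerate}
\item[(i)] It is constant along paths in $\mathcal{A}(\T^n)$.
\item[(ii)] If $q:\T^n\to\T^n$ is a $C^1$ covering map and $q\hat f=f^kq$ with $k\geq1$, then $\xi(\hat f)=\xi(f)\circ q$.
\item[(iii)] If $f$ is affine, then $\xi(f)$ is null-homotopic.
\item[(iv)] If $L_1$ is a hyperbolic automorphism of another torus, then $\xi(f\times L_1)=\sigma\circ\xi(f)\circ\mathrm{pr}_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a path, the unstable bundles, the plaque families and the conjugacies all vary continuously. They define a pair over $\T^n\times[0,1]$, which proves (i).

In (ii), let $Q$ be the linear part of $q$. The unstable foliation of $\hat f$ is the preimage of that of $f$. The map $Q^{-1}\tilde h\tilde q$ commutes with $\Z^n$. It covers a homeomorphism homotopic to the identity which takes this foliation to the linear one. By Lemma \ref{le:indep} we may use it, together with the lifted plaque family, to compute $\xi(\hat f)$. The result is the pullback of $(E,\tau)$ followed by the linear map $Q^{-1}$.

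For (iii) use $h=\mathrm{id}$, and for (iv) use $h\times\mathrm{id}$.
\end{proof}

Let $c:\T^m\to S^m$ be a map of degree one. The next lemma plays the role of the top cell splitting in \cite[Lemma 2.1]{BFJ}.

\begin{lemma}\label{le:top}
If $X$ is simply connected and $m\geq2$, then $c^*:\pi_mX\to[\T^m,X]$ is injective.
\end{lemma}

\begin{proof}
Let $Y$ be the $(m-1)$-skeleton of the product cell structure and let $\beta:S^{m-1}\to Y$ be the attaching map of the top cell. By the Puppe sequence, two elements of $\pi_mX$ have the same image exactly when their difference lies in the image of $(\Sigma\beta)^*:[\Sigma Y,X]\to\pi_mX$. The suspension of a product of circles splits as a wedge of spheres, one for each cell of positive dimension. Hence $\Sigma Y\to\Sigma\T^m$ has a left homotopy inverse. The composition of $\Sigma\beta$ with this inclusion is null-homotopic, and therefore so is $\Sigma\beta$.
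\end{proof}

\begin{lemma}\label{le:dist}
Let $a\in\pi_mX_u$ have infinite order and let $\pi:\T^n\to\T^m$ be a surjective homomorphism. Suppose that $f$ and $g$ are equivalent, and that up to $r$
$$\xi(f)=(ia)\circ c\circ\pi,\qquad \xi(g)=(ja)\circ c\circ\pi,$$
with $i,j\geq0$. Then $i=j$.
\end{lemma}

\begin{proof}
For $\xi\in[\T^n,X_u]$, let $I(\xi)$ be the set of $b\in\pi_mX_u$ such that $b\circ c\simeq\xi\circ\ell$ for some homomorphism $\ell:\T^m\to\T^n$. Every self-equivalence of $\T^n$ is homotopic to an automorphism. So Lemma \ref{le:prop} (i) and (ii) give $I(\xi(f))=\rho\, I(\xi(g))$, where $\rho$ is $r_*$ or the identity.

Let $e\geq1$ be the index of $\pi_*H_1(\T^n)$ in $H_1(\T^m)$. The degrees of the maps $\pi\ell$ are exactly the multiples of $e$, and maps $\T^m\to S^m$ are classified by their degree. By Lemma \ref{le:top},
$$I\big((ia)\circ c\circ\pi\big)=\Z\cdot eia.$$
It follows that $eia=\pm\rho(eja)$, possibly for the other choice of $\rho$. As $\rho^2=1$, applying this twice gives $ei^2a=ej^2a$. Hence $i=j$.
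\end{proof}

\section{Anosov diffeomorphisms with prescribed invariant}\label{se:real}

Here we realize the image of Morlet's homomorphism by Anosov diffeomorphisms and then prove Theorem \ref{th:crit}.

Let $m=s+u$ and write points of $\R^m$ as $(x,y)\in\R^s\times\R^u$, with $x=(x',x_s)$. Represent $\varphi\in\pi_{s-1}\Diff(\D^u,\partial)$ by a smooth compactly supported family $\varphi_{x'}$, $x'\in\R^{s-1}$, of diffeomorphisms of $\R^u$ supported in the unit ball. Cut $\R^m$ along $x_s=0$ and reglue by
\begin{equation}\label{eq:clutch}
(x',y)\longmapsto(x',\varphi_{x'}(y)).
\end{equation}
Performing the Alexander isotopy of the $\varphi_{x'}$ over $-1\leq x_s\leq0$ identifies the result with $\R^m$, by a homeomorphism that preserves $x$. We obtain a smooth structure $\cS$ on $\R^m$ which is standard outside a compact set and for which $(x,y)\mapsto x$ is a submersion.

Let $E$ be the tangent bundle along the fibers of this submersion and put $\tau_p(v)=e_p(v)-p$. The pair $(E,\tau)$ is standard outside a compact set, and its class in $\pi_mX_u$ is $\mu(\varphi)$.

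The diffeomorphism (\ref{eq:clutch}) defines an element $\theta(\varphi)\in\pi_0\Diff(\D^{m-1},\partial)$. The homomorphism $\theta$ is an iterated Gromoll map. For $m\geq6$ its target is the finite group of homotopy $m$-spheres \cite{Cerf,KM}. If $\theta(\varphi)=0$, we can use a smooth isotopy of (\ref{eq:clutch}) to the identity in place of the Alexander isotopy. This shows that there is a diffeomorphism
$$\Psi:\R^m\longrightarrow(\R^m,\cS)$$
which is the identity outside a compact set.

\begin{lemma}\label{le:real}
Let $L$ be a hyperbolic automorphism of $\T^m$ which preserves the orientations of its stable and unstable subspaces, of dimensions $s$ and $u$. Let $\varphi\in\pi_{s-1}\Diff(\D^u,\partial)$ satisfy $\theta(\varphi)=0$. Then there are $C^\infty$ Anosov diffeomorphisms $f$, smoothly isotopic to $L$ and arbitrarily $C^0$-close to it, with $\xi(f)=\mu(\varphi)\circ c$.
\end{lemma}

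We prove this after two preparatory lemmas. Choose linear coordinates in which $L(x,y)=(Ax,By)$ with $\|A\|<1$ and $\|B^{-1}\|<1$. After a translation, we may assume that $\cS$ is standard and $\Psi$ is the identity outside a closed ball $K_0$ disjoint from $\{x=0\}$. Let $P:\R^m\to\R^s$ be the $x$-component of $\Psi$. It is a smooth submersion for the standard structure.

\begin{lemma}\label{le:model}
There are a smooth diffeomorphism $F$ of $\R^m$ and a compact set $K\supset K_0$ disjoint from $\{x=0\}$ such that $F=L$ outside $K$ and
$$P\circ F=A\circ P.$$
Moreover, $F$ is smoothly isotopic to $L$ through diffeomorphisms equal to $L$ outside a fixed compact set.
\end{lemma}

\begin{proof}
Since $\det A>0$ and $\det B>0$, there is a smooth path $L_t=A_t\times B_t$ of linear isomorphisms from $L_0=L$ to $L_1=\mathrm{id}$. Push the structure $\cS\times[0,1]$ forward by $(z,t)\mapsto(L_tz,t)$. This gives a smooth structure $\hat\cS$ on $\R^m\times[0,1]$ whose slice at time $t$ is $\cS_t=(L_t)_*\cS$, and for which $(x,y,t)\mapsto(x,t)$ is a submersion.

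Let $K_1$ be a compact neighborhood of $\bigcup_tL_t(K_0)$ disjoint from $\{x=0\}$. Using a partition of unity, lift $\partial_t$ through the submersion to an $\hat\cS$-smooth vector field that equals $\partial_t$ outside $K_1\times[0,1]$. Its flow from time $t$ to time $1$ is a diffeomorphism
$$\eta_t:(\R^m,\cS_t)\longrightarrow(\R^m,\cS)$$
which preserves $x$ and is the identity outside $K_1$. Put
$$F=\Psi^{-1}\eta_0L\Psi,\qquad K=K_1\cup L^{-1}K_1.$$
Then $F$ is smooth, $F=L$ outside $K$, and $PF=AP$.

By the isotopy extension theorem there is a smooth isotopy $G_t$ of the standard $\R^m$ with $G_0=L$, such that $G_t=L_t$ near $K_0$ and $G_t=L$ outside a fixed compact set. The map $G_t$ is also a diffeomorphism from $\cS$ to $\cS_t$. Indeed, near $K_0$ this holds by definition, and away from $K_0$ and its image both structures are standard. Hence $\Psi^{-1}\eta_tG_t\Psi$ is a smooth isotopy from $F$ to $\Psi^{-1}G_1\Psi$. The last map equals $G_1$, because $G_1$ is the identity on the support of $\Psi$. Running $G_t$ backwards completes the isotopy.
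\end{proof}

The second lemma is the usual graph transform.

\begin{lemma}\label{le:graph}
Let $f^t$ be a diffeomorphism ($t\in\Z$) or a flow ($t\in\R$) on a closed manifold $V$, preserving a continuous subbundle $E\subset TV$. Suppose that $\|Df^{-t}|_E\|$ is bounded for $t\geq0$, and that $Df^t$ contracts $TV/E$ exponentially. Then $E$ has a continuous invariant complement which is contracted exponentially.
\end{lemma}

\begin{proof}
The continuous splittings $\gamma:TV/E\to TV$ form a complete affine space modeled on the sections of $\mathrm{Hom}(TV/E,E)$. The maps $\gamma\mapsto Df^{-t}\circ\gamma\circ Df^t$ commute with each other, and they are contractions for large $t$. Hence they have a common fixed point. Its image is the required complement.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:real}]
For $\varepsilon>0$ put $F_\varepsilon(z)=\varepsilon F(z/\varepsilon)$, and define $\Psi_\varepsilon$ and $P_\varepsilon$ in the same way. Since $L$ commutes with scalars, $F_\varepsilon=L$ outside $\varepsilon K$ and $P_\varepsilon F_\varepsilon=AP_\varepsilon$.

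For small $\varepsilon$ we regard $\varepsilon K$ as a subset of $\T^m$. Let $f$ be the diffeomorphism of $\T^m$ that equals $F_\varepsilon$ on $\varepsilon K$ and $L$ elsewhere. It tends to $L$ uniformly as $\varepsilon\to0$, and for small $\varepsilon$ it is smoothly isotopic to $L$ by Lemma \ref{le:model}.

Let $\omega$ be the closed $\R^s$-valued $1$-form on $\T^m$ that equals $dP_\varepsilon$ on $\varepsilon K$ and $dx$ elsewhere. Then $f^*\omega=A\omega$. So $E=\ker\omega$ is tangent to a smooth invariant foliation $\F$, and $Df$ acts on the quotient by $E$ as the contraction $A$. It remains to see that $Df$ expands $E$.

We first choose constants which do not depend on $\varepsilon$. As $\Psi(K)=K$, there are $0<R_0<R$ such that $R_0\leq|P(z)|\leq R$ and $|z|\leq R$ on $K$. Choose $k_0$ with $\|A\|^{k_0}R<R_0$. Let $\Lambda\geq1$ bound $\|DF\|$ and $\|DF^{-1}\|$. It bounds the derivatives of $F_\varepsilon^{\pm1}$ as well. Put $\nu=\|B^{-1}\|^{-1}>1$ and choose an integer $T>k_0$ with
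$$\Lambda^{-k_0}\nu^{T-k_0}\geq2.$$

Now take $\varepsilon$ so small that the ball of radius $2\varepsilon\Lambda^TR$ embeds in $\T^m$. Since $F(0)=0$, an $f$-orbit starting in $\varepsilon K$ stays in this ball for $T$ steps, and there it coincides with an orbit of $F_\varepsilon$. From step $k_0$ to step $T$ it satisfies $|P_\varepsilon|<\varepsilon R_0$, so it lies outside $\varepsilon K$. Thus at most $k_0$ of any $T$ consecutive points of an orbit lie in $\varepsilon K$.

For $v\in E$ we have $|Df(v)|\geq\nu|v|$ outside $\varepsilon K$, and $|Df(v)|\geq\Lambda^{-1}|v|$ inside. Hence $|Df^T(v)|\geq2|v|$ for all $v\in E$. By Lemma \ref{le:graph}, $f$ is Anosov, and its unstable foliation is $\F$.

Finally, extend $\Psi_\varepsilon$ by the identity to a homeomorphism of $\T^m$. It is homotopic to the identity and takes $\F$ to $\W_L$. By Lemma \ref{le:indep}, $\xi(f)=\xi(\F,\Psi_\varepsilon)$. This pair is standard outside the ball $\varepsilon K_0$, and on that ball it is a rescaling of the pair defining $\mu(\varphi)$. Therefore $\xi(f)=\mu(\varphi)\circ c$.
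\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crit}]
Choose $\varphi$ such that $a=\sigma_*\mu(\varphi)\in\pi_mX_{u+u'}$ has infinite order. Replacing $\varphi$ by a multiple, we may assume that $\theta(\varphi)=0$. For $j\geq1$, apply Lemma \ref{le:real} to $L_0$ and $j\varphi$. Call the resulting diffeomorphism $g_j$, and put $f_j=g_j\times L_1$.

Then $f_j$ is smoothly isotopic to $L$. If $g_j$ is close enough to $L_0$, its conjugacy to $L_0$ is close to the identity. It is then isotopic to the identity, because the homeomorphism group of a closed manifold is locally contractible \cite{EK}. This proves (a).

By Lemma \ref{le:prop}, $\xi(f_j)=(ja)\circ c\circ\mathrm{pr}_1$ for all $j\geq0$, and affine maps have the same invariant as $f_0$. So (b) follows from Lemma \ref{le:dist}. A connected finite cover of the torus is given by a surjective endomorphism $Q$. A lift of a positive power of $f_j$ has invariant $(ja)\circ c\circ\mathrm{pr}_1\circ Q$. Lemma \ref{le:dist} with $\pi=\mathrm{pr}_1\circ Q$ gives (c).
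\end{proof}

\section{Examples from topological Pontryagin classes}\label{se:pont}

We now verify the hypothesis of Theorem \ref{th:crit} and deduce Theorem \ref{th:torus}. Let $p_k\in H^{4k}(B\Top(u);\Q)$ be the $k$-th rational Pontryagin class. Weiss \cite{W} proved the following statement for large even $u$ and a range of $k$, which already suffices for our theorems in all large dimensions. The general form is due to Krannich and Kupers.

\begin{theorem}[{\cite[Theorem A]{KK}}]\label{th:KK}
For all $u\geq6$ and $k\geq1$ there is $b\in\pi_{4k}B\Top(u)$ with $\langle p_k,b\rangle\neq0$.
\end{theorem}

Let $\partial:\pi_{4k}B\Top(u)\to\pi_{4k-1}X_u$ be the connecting homomorphism.

\begin{lemma}\label{le:weiss}
If $6\leq u\leq2k$ and $b$ is as in Theorem \ref{th:KK}, then the image of $\partial b$ in $\pi_{4k-1}X_{2k+1}$ has infinite order.
\end{lemma}

\begin{proof}
Suppose not. Then for some $N\geq1$ the image of $Nb$ in $\pi_{4k}B\Top(2k+1)$ comes from an element
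$$v\in\pi_{4k}BO(2k+1)=\pi_{4k-1}O(2k+1),$$
and $\langle p_k,v\rangle\neq0$. Evaluation at the last basis vector is a map
$$\Top(2k+1)\longrightarrow\R^{2k+1}\setminus\{0\}\simeq S^{2k}$$
which is constant on $\Top(u)$. Hence $v$ maps to zero in $\pi_{4k-1}S^{2k}$, and so it comes from $\pi_{4k-1}O(2k)$. But for a vector bundle of rank $2k$ over $S^{4k}$, the class $p_k$ is the square of the Euler class and therefore vanishes. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:torus}]
Since $\mu$ is an isomorphism for $u\geq5$, Lemma \ref{le:weiss} shows that the hypothesis of Theorem \ref{th:crit} holds whenever
\begin{equation}\label{eq:range}
m=4k-1,\qquad 6\leq u\leq2k,\qquad u+u'\leq2k+1.
\end{equation}

Suppose first that $n=4k-1$ and that $L$ is as in the last sentence of the theorem. The conclusions are unchanged if all maps are inverted, so we may assume that the unstable dimension is the smaller of the two. Then (\ref{eq:range}) holds with $L_0=L$ and $m'=0$.

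For $l\geq2$ let $C_l$ be the companion matrix of $t^l-t^{l-1}-\dots-t-1$. The largest root of this polynomial is a Pisot unit, so $C_l$ is a hyperbolic automorphism of $\T^l$ with unstable dimension $1$. The automorphism
$$L_0=(C_2\times C_2\times C_2\times C_2\times C_3^{-1})^2$$
of $\T^{11}$ has $s=5$ and $u=6$, and it preserves both orientations. So (\ref{eq:range}) holds with $k=3$ and $u'\leq1$. Take $m'=0$ if $n=11$, and $L_1=C_{n-11}$ if $n\geq13$.
\end{proof}

\begin{rmk}\label{rm:low}
Watanabe showed that $\pi_{2u-7}\Diff(\D^u,\partial)\otimes\Q\neq0$ for all $u\geq4$; see \cite{Wa09} for odd $u$ and \cite{Wa21} for even $u$. For $u=4$, Lin and Xie \cite{LX} showed that his class is detected by the formal smooth structure, that is, its image under $\mu$ has infinite order. Applying Theorem \ref{th:crit} with $s=2u-6$, $m'=0$ and $u=4,5,6$ gives (a), (b) and (c) for $n=6,9,12$.
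\end{rmk}

\section{Anosov flows on unit tangent bundles}\label{se:flow}

Let $M=\HH^d/\Gamma$ be as in Theorem \ref{th:flow}, with $d=2k$. Let $V$ be its unit tangent bundle, of dimension $4k-1$, and let $g^t$ be the geodesic flow. Recording the foot point and the backward endpoint of a vector gives
$$V=(\HH^d\times S_\infty)/\Gamma.$$
The leaves of the weak unstable foliation $\W$ are the images of the sets $\HH^d\times\{\zeta\}$. The strong unstable leaves are Euclidean spaces, and $g^t$ maps one to another by a homothety of ratio $e^t$.

The bundle $T\W$ need not be trivial, so we replace $\xi$ by a number. Let $\STop(d)\subset\Top(d)$ be the orientation preserving subgroup, and let $\chi\in H^d(B\STop(d);\Q)$ be the Euler class. The class $p_k-\chi^2$ vanishes on $BSO(d)$, which has no rational cohomology in odd degrees. Hence it has a unique lift
$$\lambda\in H^{4k}(B\STop(d),BSO(d);\Q).$$

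Let $\tau$ be a microbundle isomorphism between two orientable vector bundles of rank $d$ over a closed oriented $(4k-1)$-manifold $V'$. Orient the bundles compatibly. Then $\tau$ defines a map
$$(V'\times[0,1],\,V'\times\{0,1\})\longrightarrow(B\STop(d),BSO(d)),$$
and we let $w(\tau)\in\Q$ be the value of $\lambda$ on the fundamental class. This number does not depend on the orientation of the bundles. It is invariant under isotopy, additive under composition, and zero if $\tau$ is linear.

Now let $\F$ be a foliation of a closed smooth manifold $V'$ with a plaque family $e$, and let $h:V'\to V$ be a homeomorphism taking $\F$ to $\W$. Orient $V'$ by $h$. Using the exponential map of the leaves of $\W$, put
$$\tau_p=\exp_{h(p)}^{-1}\circ\, h\circ e_p,\qquad w(\F,h)=w(\tau).$$

\begin{lemma}\label{le:self}
The number $|w(\F,h)|$ does not depend on $h$.
\end{lemma}

\begin{proof}
By additivity it suffices to show that $w(\W,\kappa)=0$ for every homeomorphism $\kappa$ of $V$ preserving $\W$. We have $\pi_1V=\Gamma$. By Mostow rigidity we can compose $\kappa$ with the derivative of an isometry of $M$, and so assume that it has a lift commuting with $\Gamma$. Write the first coordinate of this lift as $z'=\kappa_\zeta(z)$. By compactness, $z'$ is at uniformly bounded distance from $z$. Hence $\kappa_\zeta$ extends by the identity to $S_\infty$.

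It follows that $\tau_{(z,\zeta)}=\exp_{z'}^{-1}\kappa_\zeta\exp_z$ extends to a homeomorphism between the radial compactifications of $T_z\HH^d$ and $T_{z'}\HH^d$. Its boundary value is the map $\beta_{z,z'}$ obtained by identifying both spheres of directions with $S_\infty$. The Alexander trick gives a canonical isotopy, fixing the origin, from $\tau_{(z,\zeta)}$ to the cone on $\beta_{z,z'}$.

Let $z_t$ be the geodesic from $z'$ to $z$. The cone on $\beta_{z,z_t}$, followed by parallel transport from $z_t$ to $z'$, continues the isotopy to a linear map. Both isotopies are continuous in $(z,\zeta)$ and $\Gamma$-equivariant. Hence $w(\W,\kappa)=0$.
\end{proof}

If the weak unstable foliation $\F$ of an Anosov flow $\psi$ is homeomorphic to $\W$, we put $w(\psi)=|w(\F,h)|$.

\begin{lemma}\label{le:flowinv}
If $w(\psi)$ is defined and $\psi'$ is equivalent to $\psi$, then $w(\psi')$ is defined and equals $w(\psi)$. If $\psi$ is the geodesic flow of a negatively curved manifold, then $w(\psi)=0$ whenever it is defined.
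\end{lemma}

\begin{proof}
Invariance under diffeomorphisms is clear. The Anosov condition is open, so a path between smooth Anosov vector fields can be taken to be smooth. Structural stability with parameters \cite[Appendix A]{LMM} gives, locally along the path, a continuous family of orbit equivalences. These preserve the weak unstable foliations. So the isomorphisms $\tau$ vary continuously, and $w$ is constant.

Suppose that $\psi$ is the geodesic flow of $M'$ and that $w(\psi)$ is defined. Then $M'$ has dimension $d$ and fundamental group $\Gamma$. By Farrell and Jones \cite{FJ89}, there is a homeomorphism $\phi:M'\to M$. Its lift to the universal covers, together with the induced map of spheres at infinity, defines a homeomorphism $h$ of unit tangent bundles preserving the weak unstable foliations. Each weak unstable leaf projects to $M'$ by a $C^1$ covering map, so $\tau$ is the pullback of the topological derivative of $\phi$. Since $H^{4k-1}(M';\Q)=0$, we get $w(\psi)=0$.
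\end{proof}

\begin{proof}[Proof of Theorem \ref{th:flow}]
Let $b\in\pi_{4k}B\Top(d-1)$ be given by Theorem \ref{th:KK}. Replacing $b$ by a multiple, we may assume that $\partial b=\mu(\varphi)$, where $\varphi\in\pi_{d-1}\Diff(\D^{d-1},\partial)$ and $\theta(\varphi)=0$. We construct a smooth Anosov flow $\psi$ on $V$, topologically conjugate to $g^t$, with
$$w(\psi)=|\langle p_k,b\rangle|.$$
Applying this to the positive multiples of $b$ and using Lemma \ref{le:flowinv} proves the theorem.

\medskip\noindent\textbf{The flow.}
Represent $\varphi$ by a smooth family $\varphi_x$, $x\in\R^{d-1}$, supported in $\{|x|<1,\ |y|<1\}$. Choose a nonperiodic vector $v_0\in V$. Choose a smooth transversal $\iota(x,y)$ through $v_0$, with $x$ and $y$ near $0$ in $\R^{d-1}$, such that each map $y\mapsto\iota(x,y)$ is an isometric embedding into a strong unstable leaf. In the coordinates $(x,y,t)\mapsto g^t\iota(x,y)$, the leaves of $\W$ are the level sets of $x$.

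Cut $V$ along $t=0$ and reglue by
$$(x,y)\longmapsto\big(x,\ \varepsilon\varphi_{x/\varepsilon}(y/\varepsilon)\big).$$
The resulting manifold $V'$ is diffeomorphic to $V$, because $\theta(\varphi)=0$. The gluing map preserves $x$. So the geodesic flow and its weak and strong unstable foliations induce a smooth flow $\psi^t$ and smooth invariant foliations $\F$ and $\F^{uu}$ on $V'$.

Identify $V'$ with $V$ as a set, assigning the points of the cut to the side $t\geq0$. Then $\psi^t$ follows $g^t$, except that on reaching the disc $\{|x|,|y|\leq\varepsilon\}$ it jumps by at most $2\varepsilon$ inside its strong unstable leaf.

\medskip\noindent\textbf{Hyperbolicity.}
Let $\Lambda\geq2$ bound the norms $\|D\varphi_x^{-1}\|$ and put $T=2\log\Lambda$. Since $v_0$ is not periodic, for small $\varepsilon$ successive jumps are at least time $T$ apart. A jump shrinks vectors tangent to $\F^{uu}$ by a factor of at most $\Lambda$. Hence for $t\geq0$ the map $\psi^t$ expands them by at least
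\begin{equation}\label{eq:exp}
e^t\Lambda^{-t/T-1}=\Lambda^{-1}e^{t/2}.
\end{equation}

The geodesic flow contracts the normal bundle of $\W$ by $e^{-t}$. A jump preserves $dx$, so for small $\varepsilon$ it changes normal lengths by a factor of at most $2$. Thus $\psi^t$ multiplies normal lengths by at most $2e^{-t/2}$. The norms used here are discontinuous along the cut, but they are uniformly equivalent to continuous norms on $V'$. Lemma \ref{le:graph}, applied to $E=T\F$, shows that $\psi$ is Anosov with weak unstable foliation $\F$.

\medskip\noindent\textbf{The conjugacy.}
The point $g^{-t}\psi^t(v)$ lies in the strong unstable leaf of $v$, and a jump at time $t$ moves it by at most $2\varepsilon e^{-t}$. So the limit
$$h(v)=\lim_{t\to\infty}g^{-t}\psi^t(v)$$
exists uniformly. It lies within leafwise distance $4\varepsilon$ of $v$, and $h\psi^t=g^th$. The oscillation of $g^{-t}\psi^t:V'\to V$ at each point is bounded by a constant times $e^{-t}$. Hence $h:V'\to V$ is continuous.

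If $h(v)=h(v')$, then $\psi^t(v)$ and $\psi^t(v')$ remain within leafwise distance $8\varepsilon$ for all $t\geq0$. But $\psi^t$ restricts to diffeomorphisms between strong unstable leaves, and these expand distances by at least (\ref{eq:exp}). So $v=v'$. By invariance of domain, $h$ is a homeomorphism.

\medskip\noindent\textbf{The invariant.}
By Lemma \ref{le:self} we may compute $w(\psi)$ with the homeomorphism $V'\to V$ given by the Alexander isotopy in a flow box just below the cut. It takes $\F$ to $\W$ and is the identity outside the box. In the box it identifies $V'$ with the structure $\cS$ of Section \ref{se:real}, with base coordinates $(x,t)$ and fiber coordinate $y$. The class of this structure is $\mu(\varphi)=\partial b$.

The leaves of $\F$ are the unions of these fibers over all $t$. Passing from the fibers to these unions is the Gromoll map. So on the box the pair $(T\F,\tau)$ represents, up to sign,
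$$\sigma_*\partial b\in\pi_{4k-1}X_d\cong\pi_{4k}(B\STop(d),BSO(d)),$$
and outside the box $\tau$ is linear. The displayed element is the image of the absolute class $b$, and $\chi^2$ vanishes on spheres. Therefore
$$w(\psi)=|\langle p_k-\chi^2,b\rangle|=|\langle p_k,b\rangle|,$$
as required.
\end{proof}

{\footnotesize
\begin{thebibliography}{LMM86}

\bibitem[BFJ17a]{BFJ}
M.~Bustamante, F.~T. Farrell, and Y.~Jiang.
On negatively curved bundles with hyperbolic fibers outside the Igusa stable range.
{\em arXiv:1711.11404}, 2017.

\bibitem[BFJ17b]{BFJ2}
M.~Bustamante, F.~T. Farrell, and Y.~Jiang.
Negatively curved bundles in the Igusa stable range.
{\em arXiv:1711.11315}, 2017.

\bibitem[BL74]{BL}
D.~Burghelea and R.~Lashof.
The homotopy type of the space of diffeomorphisms. I, II.
{\em Trans. Amer. Math. Soc.}, 196:1--50, 1974.

\bibitem[Bur73]{Bur}
D.~Burghelea.
On the homotopy type of $\Diff(M^n)$ and connected problems.
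{\em Ann. Inst. Fourier}, 23(2):3--17, 1973.

\bibitem[Cer70]{Cerf}
J.~Cerf.
La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie.
{\em Publ. Math. IH\'ES}, 39:5--173, 1970.

\bibitem[EK71]{EK}
R.~D. Edwards and R.~C. Kirby.
Deformations of spaces of imbeddings.
{\em Ann. of Math. (2)}, 93:63--88, 1971.

\bibitem[FG12]{FG12}
F.~T. Farrell and A.~Gogolev.
Anosov diffeomorphisms constructed from $\pi_k(\Diff(S^n))$.
{\em J. Topol.}, 5:276--292, 2012.

\bibitem[FG14]{FG14}
F.~T. Farrell and A.~Gogolev.
The space of Anosov diffeomorphisms.
{\em J. Lond. Math. Soc. (2)}, 89:383--396, 2014.

\bibitem[FJ78]{FJ78}
F.~T. Farrell and L.~E. Jones.
Anosov diffeomorphisms constructed from $\pi_1\Diff(S^n)$.
{\em Topology}, 17:273--282, 1978.

\bibitem[FJ89]{FJ89}
F.~T. Farrell and L.~E. Jones.
A topological analogue of Mostow's rigidity theorem.
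{\em J. Amer. Math. Soc.}, 2:257--370, 1989.

\bibitem[FQ90]{FQ}
M.~H. Freedman and F.~Quinn.
{\em Topology of 4-manifolds}.
Princeton University Press, 1990.

\bibitem[Fra70]{Fr}
J.~Franks.
Anosov diffeomorphisms.
In {\em Global Analysis}, Proc. Sympos. Pure Math. XIV, pages 61--93. Amer. Math. Soc., 1970.

\bibitem[FW91]{FW}
S.~C. Ferry and S.~Weinberger.
Curvature, tangentiality, and controlled topology.
{\em Invent. Math.}, 105:401--414, 1991.

\bibitem[HPS77]{HPS}
M.~W. Hirsch, C.~C. Pugh, and M.~Shub.
{\em Invariant manifolds}.
Lecture Notes in Math. 583, Springer, 1977.

\bibitem[Kis64]{Kis}
J.~M. Kister.
Microbundles are fibre bundles.
{\em Ann. of Math. (2)}, 80:190--199, 1964.

\bibitem[KK25]{KK}
M.~Krannich and A.~Kupers.
Pontryagin--Weiss classes and a rational decomposition of spaces of homeomorphisms.
{\em arXiv:2504.20265}, 2025.

\bibitem[KM63]{KM}
M.~A. Kervaire and J.~W. Milnor.
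Groups of homotopy spheres. I.
{\em Ann. of Math. (2)}, 77:504--537, 1963.

\bibitem[KS77]{KS}
R.~C. Kirby and L.~C. Siebenmann.
{\em Foundational essays on topological manifolds, smoothings, and triangulations}.
Ann. of Math. Studies 88, Princeton University Press, 1977.

\bibitem[LMM86]{LMM}
R.~de~la Llave, J.~M. Marco, and R.~Moriy\'on.
Canonical perturbation theory of Anosov systems and regularity results for the Livsic cohomology equation.
{\em Ann. of Math. (2)}, 123:537--611, 1986.

\bibitem[LX23]{LX}
J.~Lin and Y.~Xie.
Configuration space integrals and formal smooth structures.
{\em arXiv:2310.14156}, 2023.

\bibitem[Man74]{Man}
A.~Manning.
There are no new Anosov diffeomorphisms on tori.
{\em Amer. J. Math.}, 96:422--429, 1974.

\bibitem[Wat09]{Wa09}
T.~Watanabe.
On Kontsevich's characteristic classes for higher-dimensional sphere bundles. II. Higher classes.
{\em J. Topol.}, 2:624--660, 2009. Corrigendum, {\em J. Topol.}, 15, 2022.

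\bibitem[Wat21]{Wa21}
T.~Watanabe.
Addendum to: Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$ (homological interpretation).
{\em arXiv:2109.01609}, 2021.

\bibitem[Wei21]{W}
M.~S. Weiss.
Rational Pontryagin classes of Euclidean fiber bundles.
{\em Geom. Topol.}, 25:3351--3424, 2021.

\end{thebibliography}
}
\end{document}
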